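\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Uhlenbeck systems beyond uniform ellipticity]{Gradient continuity for Uhlenbeck systems beyond uniform ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider vector-valued minimizers of $\int\varphi(|Du|)\,dx$ in dimension $n\ge2$. Ok recently proved that their gradients are H\"older continuous when $\ell(\tau)=\log\varphi'(e^\tau)$ is bi-Lipschitz. We prove gradient continuity when $\ell$ is only bi-H\"older with exponent $\alpha\ge1-\frac1{100n}$, and gradient H\"older continuity when this condition is also invariant under rescaling of intervals. The second derivative $\varphi''$ may blow up, or vanish almost everywhere, and the constants do not depend on the target dimension. The continuity theorem needs no condition at the origin, and in this generality the order $1/n$ is optimal: for $n\ge18$ and every $\alpha<1-\frac2{n-10}$ we construct a uniformly convex radial integrand with a Lipschitz minimizer that is not $C^1$.
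\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the continuity of the gradient of local minimizers $u:\Omega\to\R^N$ of
\begin{equation}\label{energy}
 \int_\Omega\varphi(|Du|)\,dx,\qquad\Omega\subset\R^n\text{ open},\quad n\ge2,\quad N\ge1.
\end{equation}
We ask how much ellipticity may be lost at nonzero values of the gradient. Throughout, $\varphi:[0,\infty)\to[0,\infty)$ is convex, $\varphi(0)=0$, and $\varphi'$ is continuous and positive on $(0,\infty)$. A local minimizer is a map $u\in W^{1,1}_{\rm loc}$ which, on each ball $B\Subset\Omega$, has finite and least energy in $u+W^{1,1}_0(B;\R^N)$.

Everywhere regularity for \eqref{energy} goes back to Uhlenbeck \cite{U}, and to Tolksdorf \cite{T} and Acerbi and Fusco \cite{AF} for subquadratic growth. Diening, Stroffolini and Verde \cite{DSV} obtained $C^{1,\gamma}$-regularity under the uniform ellipticity condition
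\begin{equation}\label{uniform}
 0<p-1\le\frac{t\varphi''(t)}{\varphi'(t)}\le q-1<\infty
\end{equation}
and a H\"older condition on $\varphi''$. The result closest to ours is due to Ok \cite[Theorem~1.1]{Ok}. It gives $C^{1,\gamma}$-estimates, depending on $n,N,p,q$, as soon as $\varphi'$ is locally absolutely continuous and \eqref{uniform} holds almost everywhere.

Beyond \eqref{uniform}, gradient continuity is known for systems in which ellipticity fails only at the origin \cite{Ts}, and continuity of a truncated gradient is known when it fails on a ball \cite{BDGP}. For scalar problems, see \cite{DS,CF,Mo} and the planar results of Lamy and Tione \cite{LT}, which include a wide class of radial integrands. Mooney \cite{Mo} showed that uniform convexity does not give $C^1$-regularity for nonradial scalar integrands. The scalar arguments rely on comparison principles for $u$ and its directional derivatives, which are not available for systems.

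To state our hypotheses, put
\[
 \ell(\tau):=\log\varphi'(e^\tau),\qquad\tau\in\R,
\]
and write $h[I]:=h(\max I)-h(\min I)$ for a function $h$ and a compact interval $I$. The hypothesis of \cite[Theorem~1.1]{Ok} says precisely that $\ell$ is bi-Lipschitz. We replace it by
\begin{equation}\label{H}
 L^{-1}|I|^{1/\alpha}\le\ell[I]\le L|I|^\alpha\qquad\text{for }|I|\le1,
\end{equation}
where $0<\alpha\le1\le L$. We also consider the rescaled version
\begin{equation}\label{QS}
 L^{-1}\Big(\frac{|I'|}{|I|}\Big)^{1/\alpha}\le\frac{\ell[I']}{\ell[I]}\le L\Big(\frac{|I'|}{|I|}\Big)^{\alpha}
 \qquad\text{for }I'\subset I,\ 0<|I|\le1 .
\end{equation}
Under \eqref{H}, $\varphi$ is an N-function, both $\varphi$ and its conjugate are doubling, and local minimizers are the weak solutions in $W^{1,\varphi}_{\rm loc}$ of the Euler--Lagrange system.

\begin{theorem}\label{thm:main}
Assume \eqref{H} with $\alpha\ge1-\frac1{100n}$. Then every local minimizer $u$ of \eqref{energy} belongs to $C^1(\Omega;\R^N)$. If $B_{2r}\Subset\Omega$ and $M:=\varphi^{-1}\big(\fint_{B_{2r}}\varphi(|Du|)\,dx\big)$, then for $x,y\in B_r$,
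\begin{equation}\label{est:log}
 |Du(x)|\le CM,\qquad|Du(x)-Du(y)|\le CM\Big(\log\frac{4r}{|x-y|}\Big)^{-8}.
\end{equation}
If \eqref{QS} also holds, then
\begin{equation}\label{est:holder}
 |Du(x)-Du(y)|\le CM\Big(\frac{|x-y|}r\Big)^\gamma .
\end{equation}
Here $C$ and $\gamma>0$ depend only on $n$ and $L$.
\end{theorem}

Condition \eqref{uniform} implies \eqref{H} and \eqref{QS} with $\alpha=1$. We therefore recover the $C^{1,\gamma}$-estimate of \cite{Ok}, now independently of $N$. Both conditions also hold in the following examples, to which \cite[Theorem~1.1]{Ok} does not apply.
\begin{itemize}
\item $\varphi'(t)=\int_0^t|s-1|^\vartheta\,ds$ with $0<|\vartheta|\le\frac1{100n}$.
\item $\ell(\tau+1)=\ell(\tau)+1$, and the increment of $\ell$ on each triadic interval of length at most one is shared among its thirds in the proportions $\frac13+\eta,\frac13-2\eta,\frac13+\eta$, with $\eta>0$ small. Here $\varphi''=0$ almost everywhere.
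\end{itemize}
By H\"older's inequality, the theorem also replaces the $L^\infty$ bounds in \eqref{uniform} by integral bounds.

\begin{corollary}
Let $\varphi'$ be locally absolutely continuous on $(0,\infty)$, and set $h(t)=t\varphi''(t)/\varphi'(t)$. If $\sup_{s>0}\int_s^{2s}(h^{100n}+h^{-100n})\frac{dt}t<\infty$, then local minimizers are $C^1$ and satisfy \eqref{est:log}.
\end{corollary}

For continuity alone, nothing is needed at the origin.

\begin{theorem}\label{thm:local}
Let $\alpha\ge1-\frac1{100n}$. Suppose that for each $t_0>0$ there is an $L$ such that \eqref{H} holds for $I\subset[\log t_0,\infty)$. Then every local minimizer of \eqref{energy} is $C^1$.
\end{theorem}

One would most like to prove this for every strictly convex $\varphi$. That statement is false, and $1-\alpha$ must indeed be of order at most $1/n$.

\begin{theorem}\label{thm:example}
Let $n\ge18$ and $\frac2{n-10}<\vartheta<1$. There is an integrand $\varphi\in C^1([0,\infty))$, smooth except at $t=1$, with $\varphi'(0)>0$ and
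\[
 C^{-1}\big(1+|t-1|^{-\vartheta}\big)\le\varphi''(t)\le C\big(1+|t-1|^{-\vartheta}\big),
\]
for which \eqref{energy} has a Lipschitz, one-homogeneous local minimizer $u:\R^n\to\R^{n-10}$ that is not differentiable at the origin.
\end{theorem}

This integrand is uniformly convex and has quadratic growth. It satisfies \eqref{H} and \eqref{QS} on every half-line $[\log t_0,\infty)$ with $\alpha=1-\vartheta$. Thus the infimum $\alpha_n$ of the exponents for which Theorem~\ref{thm:local} holds satisfies
\[
 \frac1{100n}\le1-\alpha_n\le\frac2{n-10}\qquad(n\ge18).
\]

The proof of Theorems~\ref{thm:main} and~\ref{thm:local} centers on $w=|Du|\varphi'(|Du|)$. As in \cite{U,DSV}, this function is a subsolution, but now of an operator without ellipticity bounds, so the weak Harnack inequality cannot be used. We observe that the flux of $w$ is the divergence of an explicit symmetric tensor whose truncations are nonnegative. This gives a De Giorgi lemma involving only increments of $\varphi'$. Following the idea in \cite{Ok} of keeping the comparison problem nonlinear, we then freeze $Du/|Du|$ and compare $w$ with solutions of $\sum_i\partial_i^2\beta_i(z)=0$. Reflection yields a growth lemma for this equation whose constants are \emph{polynomial} in the ellipticity. When $Du/|Du|$ is not nearly constant, we localize in its values, using a bound for its gradient of the type found in \cite[Lemma~4.4]{Ok}.

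We do not determine $\alpha_n$ exactly, nor whether \eqref{QS} is needed for \eqref{est:holder}. Our example uses $\varphi'(0)>0$, and we do not know a counterexample among strictly convex N-functions.

Section~\ref{sec:prelim} fixes notation and gives two general lemmas. Section~\ref{sec:level} derives the level set estimates. Theorems~\ref{thm:main} and~\ref{thm:local} are proved in Section~\ref{sec:cont}, and Theorem~\ref{thm:example} in Section~\ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}

We write $Q_\rho=(-\rho,\rho)^n$, $s_\pm=\max\{\pm s,0\}$, and $\diver^2F=\sum_{i,j}\partial_i\partial_jF_{ij}$. Matrices carry the Euclidean norm. In Sections~\ref{sec:prelim}--\ref{sec:cont}, the constants $c,C>0$ and the constants implicit in $\asymp$ depend only on $n$ and $L$. Since \eqref{H} and \eqref{QS} become weaker as $\alpha$ decreases, we fix
\[
 \alpha=1-\frac1{100n},\qquad\epsilon:=\frac1\alpha-1=\frac1{100n-1}.
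\]

Until the approximation at the end of Section~\ref{sec:cont}, we work in the following \emph{smooth setting}. The function $\ell$ is smooth, $\ell'>0$, and $\ell'=1$ near $-\infty$, so that $\varphi$ is quadratic near zero. Condition \eqref{H}, and \eqref{QS} when invoked, hold on $[\log t_0,\infty)$. The map $u$ is a smooth solution of $\diver\sigma=0$, where
\[
 v=|Du|,\quad a=\varphi'(v),\quad w=va,\quad\Theta=\frac{Du}v,\quad\sigma=a\Theta,\quad P=\Theta^T\Theta .
\]
Where $Du=0$, let $\Theta$ be a fixed unit matrix. We have $0\le P\le I_n$, and $\sigma$, $w$, $wP$ are smooth. Regarding $v$ and $a$ as increasing functions of $w$, define the smooth functions
\[
 f(w)=\varphi(v),\qquad g(w)=w-\varphi(v),\qquad b(w)=\log(a/v).
\]
Since $df=a\,dv=w\,d\log v$ and $dg=v\,da=w\,d\log a$,
\begin{equation}\label{fgb}
 f',g'>0,\qquad f'+g'=1,\qquad wb'=g'-f'.
\end{equation}

Suppose that $|Du|\le M$ in a ball and $M\ge2t_0$. Replace $u$ by $u/M$ and $\varphi(t)$ by $\varphi(Mt)/(M\varphi'(M))$, which translates the graph of $\ell$. We call the resulting solution \emph{normalized}. It satisfies $0\le v,a,w\le1$, and it stays normalized under $u\mapsto u(r\,\cdot)/r$. A level $w\in[\frac12,\frac54]$ corresponds to $v,a\in[\frac12,\frac54]$. On subintervals $I$ of this range, $f[I]$ and $g[I]$ are comparable to the increments of $\log v$ and $\log a$, and they add up to $|I|$. Hence \eqref{H} gives
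\begin{equation}\label{Hw}
 f[I],\ g[I]\ge c|I|^{1+\epsilon}\qquad\text{for }I\subset[\tfrac12,\tfrac54].
\end{equation}
Likewise $|I'|/|I|$ lies between $f[I']/f[I]$ and $g[I']/g[I]$, so \eqref{QS} gives
\begin{equation}\label{QSw}
 c\Big(\frac{|I'|}{|I|}\Big)^{1+\epsilon}\le\frac{f[I']}{f[I]},\ \frac{g[I']}{g[I]}\le C\Big(\frac{|I'|}{|I|}\Big)^{\frac1{1+\epsilon}}
 \quad\text{for }I'\subset I\subset[\tfrac12,\tfrac54].
\end{equation}

Our substitute for the Sobolev inequality is the dual form of Aleksandrov's estimate. Such inequalities are well known, see \cite{FS,Se,GRS}, and we include the short proof.

\begin{lemma}\label{lem:sob}
Let $0<r<R\le1$. Let $T\ge0$ be a continuous symmetric matrix field on $\overline B_R$ with least eigenvalue $\lambda$. If $\diver^2T\ge-\mu$ in $B_R$, where $0\le\mu\in L^1$, then
\[
 \|\lambda\|_{L^{n/(n-1)}(B_r)}\le\frac C{(R-r)^2}\int_{B_R}(|T|+\mu)\,dx.
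\]
\end{lemma}

\begin{proof}
Take $0<h\in C^\infty(\overline B_2)$ with $\|h\|_{L^n(B_2)}\le1$. The problem $\det D^2\psi=h^n$ in $B_2$, $\psi=0$ on $\partial B_2$, has a smooth convex solution \cite[Chapter~17]{GT}. By Aleksandrov's estimate \cite[Lemma~9.2]{GT} and convexity, $|\psi|+|D\psi|\le C$ in $B_1$. Moreover $T:D^2\psi\ge\lambda\Delta\psi\ge n\lambda h$. Test the inequality with $-\eta\psi\ge0$, where $\eta$ is a cutoff between $B_r$ and $B_R$. This bounds $\int_{B_r}\lambda h$ by the stated right-hand side, and we take the supremum over $h$.
\end{proof}

We shall use operators
\begin{equation}\label{model}
 \cL z=\sum_{i=1}^n\partial_i^2\beta_i(z)=\sum_{i=1}^n\partial_i\big(\beta_i'(z)\partial_iz\big),
\end{equation}
where each $\beta_i'$ is Lipschitz on $\R$ and lies between two positive constants. For $0\le m\in L^\infty$, the Dirichlet problem for $-\cL z+mz$ on a box $U$, with right-hand side in $W^{-1,2}$, is solvable in $W^{1,2}$ by Schauder's fixed point theorem. The following comparison principle is classical; compare \cite[Theorem~10.7]{GT}.

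\begin{lemma}\label{lem:comp}
Let $z_1,z_2\in W^{1,2}(U)$ satisfy $-\cL z_1+mz_1\le-\cL z_2+mz_2$ and $(z_1-z_2)_+\in W^{1,2}_0(U)$. Then $z_1\le z_2$.
\end{lemma}

\begin{proof}
Test with $Z_s=\min\{(z_1-z_2)_+,s\}$. Since $\beta_i'$ is Lipschitz, $\int|DZ_s|^2$ is at most a fixed multiple of $s^2\int_{\{0<z_1-z_2<s\}}|Dz_2|^2=o(s^2)$. By Poincar\'e's inequality, $|\{z_1-z_2\ge s\}|\to0$ as $s\to0$.
\end{proof}

\section{Double divergence structure and level set estimates}\label{sec:level}

Let $u$ be normalized. Set $J_i=\sum_j\partial_j\sigma_i\cdot\partial_ju$, where $\sigma_i$ is the $i$th column of $\sigma$, and put $\mu=\diver J$. From $\sigma=e^{b(w)}Du$, $\diver\sigma=0$ and \eqref{fgb}, we obtain
\begin{gather}
 \diver(wP)=D[f(w)],\label{stress}\\
 J=D[f(w)]+wPD[b(w)]=\big(f'(w)(I_n-P)+g'(w)P\big)Dw.\label{J}
\end{gather}
The last matrix lies between $0$ and $I_n$. Also $\mu=\sum_j\partial_j\sigma:\partial_jDu\ge0$, and $\mu=w|D\Theta|^2+Da\cdot Dv$ where $w>0$. Therefore
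\begin{equation}\label{bochner}
 J\cdot Dw\ge|J|^2,\qquad\diver J=\mu\ge w|D\Theta|^2\one_{\{w>0\}}.
\end{equation}
For $k\in[\frac34,\frac54]$, define
\[
 \Phi_k(w)=\int_k^w\big(1-b(t)+b(k)\big)f'(t)\,dt,\quad
 \Psi_k(w)=\int_k^w\big(1+b(t)-b(k)\big)g'(t)\,dt,
\]
\[
 T_k=\Phi_k(w)(I_n-P)+\Psi_k(w)P,\qquad T_k^\pm=\pm T_k\one_{\{\pm(w-k)>0\}}.
\]

\begin{lemma}\label{lem:T}
The tensor $T_k$ is smooth and $\diver T_k=J$. Moreover,
\begin{gather}
 \big|T_k-(f(w)-f(k))(I_n-P)-(g(w)-g(k))P\big|\le C|w-k|^2,\label{Tlin}\\
 c(w-k)_\pm^{1+\epsilon}I_n\le T_k^\pm\le C(w-k)_\pm I_n,\label{Tpos}\\
 \diver^2T_k^+\ge\mu\one_{\{w>k\}},\qquad\diver^2T_k^-\ge-\mu.\label{Tsub}
\end{gather}
\end{lemma}

\begin{proof}
Differentiating in $w$ and using \eqref{fgb} shows that
\begin{equation}\label{diff}
 \Psi_k(w)-\Phi_k(w)=(b(w)-b(k))w.
\end{equation}
Thus $T_k=\Phi_k(w)I_n+(b(w)-b(k))wP$, and \eqref{stress} and \eqref{J} give $\diver T_k=J$.

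By \eqref{fgb}, $|b(t)-b(k)|\le|\log(t/k)|$. This proves \eqref{Tlin} and the upper bound in \eqref{Tpos}. As $\log\frac52<1$, the lower bound follows from \eqref{Hw} when $w\ge\frac12$. By \eqref{diff}, the larger of $\Phi_k$ and $\Psi_k$ always has nonnegative derivative. So $\max\{\Phi_k,\Psi_k\}$ is nondecreasing, and it is at most $-c$ for $w\le\frac12$. This completes \eqref{Tpos}.

Finally, $\diver T_k^\pm=h(w)J$ with the nondecreasing function $h=\pm\one_{\{\pm(\cdot-k)>0\}}$. Smoothing $h$ and using $J\cdot Dw\ge0$ gives $\diver(h(w)J)\ge h(w)\mu$.
\end{proof}

For balls with a common center, and a compact interval $I$, set
\begin{gather*}
 \E(r)=\min_{|\Theta_0|=1,\ k\in[\frac34,\frac54]}\fint_{B_r}\big(|\Theta-\Theta_0|^2+|w-k|^2\big)dx,\\
 \D(r,I)=\fint_{B_r}\dist(w,I)\,dx.
\end{gather*}
Let $v_k,a_k\in[\frac34,\frac54]$ be the values of $v,a$ at the level $w=k$. Since $v$ and $a$ increase together,
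\begin{equation}\label{lip}
 |v-v_k|+|a-a_k|\le C|w-k|.
\end{equation}
In particular, $\fint_{B_r}|Du-(Du)_{B_r}|^2\le C\E(r)$.

\begin{lemma}\label{lem:excess}
Let $|\Theta_0|=1$, $P_0=\Theta_0^T\Theta_0$ and $k\in[\frac34,\frac54]$, and put $S(t)=f(t)(I_n-P_0)+g(t)P_0$. There is a smooth matrix field $G$ with $\diver^2G=0$ and
\begin{equation}\label{null}
 |S(w)-S(k)-G|+|T_k-G|\le C\big(|\Theta-\Theta_0|^2+|w-k|^2\big).
\end{equation}
Furthermore, for $0<\tau\le\frac14$,
\begin{gather}
 \int_{B_{3r/4}}\mu\,dx\le Cr^{n-2}\E(r),\label{mu}\\
 \E(\tau r)\le C\tau^2\E(r)+C\tau^{-n}\fint_{B_{r/2}}|w-k|^2\,dx.\label{harm}
\end{gather}
\end{lemma}

\begin{proof}
Take
\begin{align*}
 G&=a_k\big[(\Theta_0:Du)I_n-\Theta_0^TDu\big]+v_k\Theta_0^T\sigma-kI_n\\
  &=(a_kv\,\Theta_0:\Theta-k)I_n+(v_ka-a_kv)\Theta_0^T\Theta .
\end{align*}
The bracket is annihilated by $\diver^2$ for every map $u$, and $\diver\sigma=0$. Hence $\diver^2G=0$. Since $\Theta_0:\Theta=1-\frac12|\Theta-\Theta_0|^2$, \eqref{lip} shows that both $G$ and $S(w)-S(k)$ equal
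\[
 a_k(v-v_k)(I_n-P_0)+v_k(a-a_k)P_0
\]
up to the error allowed in \eqref{null}. With \eqref{Tlin}, this proves \eqref{null}. Testing $\mu=\diver^2(T_k-G)$ with a cutoff, for the optimal $\Theta_0$ and $k$, gives \eqref{mu}.

We have $\Delta u=\diver(Du-\frac{v_k}{a_k}\sigma)$ and $|Du-\frac{v_k}{a_k}\sigma|\le C|w-k|$. If $h$ is the harmonic replacement of $u$ in $B_{r/2}$, it follows that $\fint_{B_{\tau r}}|Du-Dh(0)|^2$ is bounded by the right-hand side of \eqref{harm}. A unit matrix $\Theta_1$ nearest to $Dh(0)/v_k$ satisfies $|\Theta-\Theta_1|\le C(|Du-Dh(0)|+|w-k|)$, and \eqref{harm} follows.
\end{proof}

\begin{lemma}\label{lem:DG}
Let $u$ be normalized in $B_r$, $k\in[\frac78,\frac98]$ and $0<d\le\frac18$.
\begin{enumerate}
\item[(a)] If $\fint_{B_r}(w-k)_+\le cd^{1+n\epsilon}$ with $c$ small enough, then $w\le k+d$ in $B_{r/2}$.
\item[(b)] For each $\eta\in(0,1)$ there is $c_\eta=c_\eta(n,L)>0$ such that
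\[
 \fint_{B_r}(k-w)_++\E(r)\le c_\eta d^{1+n\epsilon}\ \Longrightarrow\ \fint_{B_{r/2}}(k-d-w)_+\le\eta\E(r).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r=1$, and use upper signs for (a) and lower signs for (b). Put $r_j=\frac12+2^{-j-2}$, $k_j=k\pm(1-2^{-j})d$ and
\[
 y_j=d^{-1-n\epsilon}\int_{B_{r_j}}(w-k_j)_\pm\,dx.
\]
Let $e=0$ in case (a) and $e=d^{-1-n\epsilon}\E(1)$ in case (b). Pointwise,
\[
 (w-k_{j+1})_\pm\le\Big(\frac{2^{j+1}}d\Big)^{\frac{1+n\epsilon}{n-1}}(w-k_j)_\pm^{(1+\epsilon)\frac n{n-1}} .
\]
Lemma~\ref{lem:sob} for $T^\pm_{k_j}$, together with \eqref{Tpos}, \eqref{Tsub} and \eqref{mu}, therefore gives
\[
 y_{j+1}\le C^{j+1}(y_j+e)^{n/(n-1)},\qquad C>1.
\]
Set $\lambda=C^{1-n}$. If $c'$ is small in terms of $\eta$, the bounds $y_j\le c'\lambda^j$ and $\eta e\le c'\lambda^j$ imply $y_{j+1}\le c'\lambda^{j+1}$. The hypothesis gives $y_0\le c'$. Hence $y_j\le c'\lambda^j$ up to and including the first $j$, if there is one, with $c'\lambda^j<\eta e$. Thus $\inf_jy_j\le\eta e$, which gives both claims after adjusting $\eta$ by a dimensional factor.
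\end{proof}

\begin{corollary}\label{cor:sup}
In the smooth setting, every solution in $B_{2r}$ satisfies
\[
 \sup_{B_{3r/2}}|Du|\le C\varphi^{-1}\Big(\fint_{B_{2r}}\varphi(|Du|)\,dx\Big)+Ct_0.
\]
\end{corollary}

\begin{proof}
Let $x_1$ maximize $d(x)^nw(x)$ on $\overline B_{7r/4}$, where $d(x)=\frac74r-|x|$. Then $w\le\frac{32}{31}w(x_1)$ in $B=B_{cd(x_1)}(x_1)$. If $v(x_1)\ge2t_0$, normalize in $B$ with $M\varphi'(M)=\frac{32}{31}w(x_1)$. Lemma~\ref{lem:DG}(a), with $k=\frac78$ and $d=\frac1{16}$, then forces $\fint_Bw\ge cw(x_1)$. In either case
\[
 \sup_{B_{3r/2}}w\le C\fint_{B_{2r}}w\,dx+Ct_0\varphi'(2t_0).
\]
For $t\ge2t_0$, \eqref{H} gives $\varphi(t)\le t\varphi'(t)\le Ct\varphi'(t/2)\le C\varphi(t)$. The concavity of $\varphi^{-1}$ finishes the proof.
\end{proof}

\section{Gradient continuity under H\"older ellipticity}\label{sec:cont}

\subsection{The comparison equation}

The next lemma uses Aleksandrov's reflection principle. See \cite{FVV} for this principle in the setting of anisotropic filtration equations.

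\begin{lemma}\label{lem:growth}
There is $c_*=c_*(n)>0$ with the following property. Let $0<\theta\le1\le\Lambda$ and $0<\rho\le c_*\theta\Lambda^{-2}$, and let $\cL$ be as in \eqref{model} with
\[
 \Lambda^{-1}t^{1+\frac1{4n}}\le\beta_i(t)\le t\qquad(0\le t\le1).
\]
If $0\le z\in W^{1,2}(Q_1)$, $\cL z\le0$ and $|\{z\ge1\}\cap Q_\rho|\ge\theta|Q_\rho|$, then $z\ge\rho^{n+1}$ in $Q_\rho$.
\end{lemma}

\begin{proof}
Let $E=\{z\ge1\}\cap Q_\rho$, and let $\psi\in W^{1,2}_0(Q_1)$ solve $-\cL\psi=\one_E(1-\psi)$. It is continuous by the De Giorgi--Nash theorem, and $0\le\psi\le\min\{1,z\}$ by Lemma~\ref{lem:comp}. Put $m=\int_E(1-\psi)$.

For $0<s\le1$, let $-h''=\one_{(-s,s)}$ and $h(\pm1)=0$, so that $0\le h\le s$. The test function $h(x_i)\prod_{j\ne i}(1-x_j^{2l})$ is concave in each variable. Letting $l\to\infty$, we get
\begin{equation}\label{slab}
 \int_{Q_1\cap\{|x_i|<s\}}\beta_i(\psi)\,dx\le sm.
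\end{equation}
With $s=1$ this gives $|E|\le2m+|\{\psi>\frac12\}|\le6\Lambda m$. Hence
\[
 m\ge\frac{\theta\rho^n}{2\Lambda}\ge\frac{\rho^{n+1}}{2c_*}.
\]
With $s=3\rho$, \eqref{slab} and Jensen's inequality give
\[
 \int_{Q_1\cap\{|x_i|<3\rho\}}\psi\,dx\le C\rho(\Lambda m)^{\frac{4n}{4n+1}}\le C\Lambda\rho^{1/2}m\le Cc_*^{1/2}m.
\]
Testing with a cutoff equal to one on $Q_{1/2}$ gives $m\le C\int_{Q_1}\psi$. All these constants depend only on $n$. For small $c_*$ there is thus a point $\bar x$ with $\psi(\bar x)\ge cm$ and $|\bar x_i|\ge3\rho$ for every $i$.

Let $\rho\le t<1$. In $Q_1\cap\{x_i>t\}$ we have $\cL\psi=0$. The reflection of $\psi$ in $\{x_i=t\}$ is a nonnegative supersolution there, so it dominates $\psi$ by Lemma~\ref{lem:comp}. The same holds in $\{x_i<-t\}$. Every $y\in Q_\rho$ is reached from $\bar x$ by reflecting successively in the planes $x_i=(\bar x_i+y_i)/2$, and none of these reflections decreases $\psi$. Thus $\psi(y)\ge cm\ge\rho^{n+1}$ if $c_*$ is small.
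\end{proof}

We now choose the operator. Given $0<\delta\le\frac14$, extend $f$ from $[\frac12,\frac54]$ to $\R$ with slope $\frac12$. Let $f_\delta$ be its convolution with the standard even mollifier of radius $\delta^2$, and put $g_\delta(t)=t-f_\delta(t)$. By \eqref{Hw},
\begin{equation}\label{moll}
 f_\delta',\ g_\delta'\ge c\delta^{2\epsilon}\ \text{ on }\R,\qquad|f_\delta-f|+|g_\delta-g|\le2\delta^2\ \text{ on }[\tfrac12,\tfrac54].
\end{equation}
The inequalities \eqref{Hw} and \eqref{QSw} survive averaging over translates, so they pass to $f_\delta,g_\delta$ on $[\frac58,\frac98]$. For a constant symmetric matrix $0\le P_0\le I_n$, set
\[
 S_\delta(t)=f_\delta(t)(I_n-P_0)+g_\delta(t)P_0,\qquad\cL z=\diver^2S_\delta(z).
\]
We always take coordinates, and cubes, in which $P_0$ is diagonal. Then $\cL$ has the form \eqref{model}, and each $\beta_i$ is a convex combination of $f_\delta$ and $g_\delta$. Let $R_0=1/(4\sqrt n)$ and $R\in[R_0,2R_0]$, so that $Q_R\subset B_{1/2}$.

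\begin{lemma}\label{lem:osc}
Let $I\subset[\frac78,\frac98]$ have sufficiently small length $\delta$, and put $\rho=\delta^{3\epsilon}$. If $z\in W^{1,2}(Q_R;I)$ solves $\cL z=0$, then $z(Q_{\rho R})$ lies in an interval $I'\subset I$ with $|I'|\le\delta-\delta^{21/20}$. Under \eqref{QS}, one can take $|I'|\le\delta^{1+\nu}$ with $\nu=\nu(n,L)\in(0,\frac14)$.
\end{lemma}

\begin{proof}
One of the functions $2(z-\min I)/\delta$ and $2(\max I-z)/\delta$ is at least $1$ on half of $Q_{\rho R}$. After the corresponding affine change of the $\beta_i$, Lemma~\ref{lem:growth} applies to it with $\Lambda=C\delta^{-\epsilon}$. This removes a length $\frac12\delta\rho^{n+1}\ge\delta^{21/20}$ from $I$, because $3(n+1)\epsilon<\frac1{20}$.

Assume \eqref{QS}. We construct nested intervals $I_j$, with $I_0=I$ and $|I_{j+1}|=(1-c)|I_j|$, such that $z$ takes values in $I_j$ on
\[
 U_j=\big\{x:|x_i|<R\rho_0^j(\beta_i[I_j]/\delta)^{1/2}\text{ for all }i\big\}\subset Q_R.
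\]
Given $I_j$, write $m=\min I_j$ and take as a new unknown
\[
 Z=\frac{f_\delta(z)-f_\delta(m)}{f_\delta[I_j]}+\frac{g_\delta(z)-g_\delta(m)}{g_\delta[I_j]}\in[0,2].
\]
Rescale $U_j$ to $Q_1$. The nonlinearities of the equation become $(\beta_i(z)-\beta_i(m))/\beta_i[I_j]$, which are convex combinations of the two summands of $Z$. By \eqref{QSw}, they lie between $cZ^{(1+\epsilon)^2}$ and $Z$. The same holds for $2-Z$ at the other endpoint. As $(1+\epsilon)^2\le1+\frac1{4n}$, Lemma~\ref{lem:growth} applies with $\theta=\frac12$, $\Lambda=C$ and a fixed $\rho_0=\rho_0(n,L)$. Hence $Z$ or $2-Z$ is at least $\rho_0^{n+1}$ on $\rho_0U_j$. By \eqref{QSw}, this removes a fixed fraction of $I_j$. This defines $I_{j+1}$, and $U_{j+1}\subset\rho_0U_j$.

By \eqref{Hw}, $U_j\supset Q_s$ with $s=c^{j+1}\delta^{\epsilon/2}R$. Thus $U_j\supset Q_{\rho R}$ for some $j\ge c\log(1/\delta)$, and the claim follows.
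\end{proof}

\begin{lemma}\label{lem:stab}
Let $z$ and the matrix field $F$ be Lipschitz on $Q=Q_R$, let $V,H\in L^2(Q;\R^n)$, and let $\tilde z\in z+W^{1,2}_0(Q)$. Suppose that
\[
 \cL z=\diver V+\diver H+\diver^2F,\qquad\cL\tilde z=\diver V.
\]
Then
\begin{equation}\label{stab2}
 \|z-\tilde z\|_{L^2}\le C\delta^{-2\epsilon}\big(\|H\|_{L^2(Q)}+\|F\|_{L^2(Q)}+\|F\|_{L^2(\partial Q)}\big).
\end{equation}
If $H=0$, then also
\begin{equation}\label{stab1}
 \|z-\tilde z\|_{L^2}^2\le C\delta^{-2\epsilon}\|z-\tilde z\|_{L^\infty}\big(\|F\|_{L^{20/19}(Q)}+\|F\|_{L^1(\partial Q)}\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $X=f_\delta(z)-f_\delta(\tilde z)$ and $Y=g_\delta(z)-g_\delta(\tilde z)$. These functions belong to $W^{1,2}_0(Q)$, $X+Y=z-\tilde z$, and $XY\ge c\delta^{2\epsilon}(z-\tilde z)^2$ by \eqref{moll}. Solve $\Delta\psi=X+Y$ with $\psi=0$ on $\partial Q$. Odd reflection gives $\|\psi\|_{W^{2,s}}\le C_s\|z-\tilde z\|_{L^s}$ for $1<s<\infty$.

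In the orthonormal sine basis of $L^2(Q)$, the coefficients of $P_0:D^2\psi$ are $p_\xi(X_\xi+Y_\xi)$ with $0\le p_\xi\le1$. Hence
\[
 \langle\cL z-\cL\tilde z,\psi\rangle=\sum_\xi\big((1-p_\xi)X_\xi+p_\xi Y_\xi\big)(X_\xi+Y_\xi)\ge\sum_\xi X_\xi Y_\xi=\int_QXY.
\]
The left-hand side equals $\int_Q(F:D^2\psi-H\cdot D\psi)-\int_{\partial Q}F\mathbf n\cdot D\psi$. The trace theorem gives \eqref{stab2}. The bound $\|D^2\psi\|_{L^{20}}+\|D\psi\|_{L^\infty}\le C\|z-\tilde z\|_{L^\infty}$ gives \eqref{stab1}.
\end{proof}

\subsection{Decay of the excess}

For $0<s\le1$, let $\varpi(s)=(1+\log\frac1s)^{-8}$. Under \eqref{QS}, let instead $\varpi(s)=s^\gamma$ with $\gamma=\gamma(n,L)>0$ sufficiently small. We first show that a small excess persists over many scales.

\begin{lemma}\label{lem:persist}
There are $\tau\in(0,\frac14)$ and $C_1\ge1$ such that the following holds for small $\delta$. Let $u$ be normalized in $B_r$, let $I\subset[\frac9{10},\frac{11}{10}]$ with $|I|\le\delta$, and let $I^*$ be the closed $\delta^{5/4}$-neighborhood of $I$. If $\D(r,I)+\E(r)\le\delta^{27/20}$, then
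\[
 \D(\tau^ir,I^*)+\E(\tau^ir)\le2^{-i}\E(r)+C_1|I^*|^2\qquad\text{for }1\le i\le\delta^{-1/20}.
\]
\end{lemma}

\begin{proof}
Let $d=\delta^{13/10}$, and let $I_i\subset I^*$ be the closed $id$-neighborhood of $I$. We have $\frac{13}{10}(1+n\epsilon)<\frac{27}{20}$. So for any fixed $\eta$ and small $\delta$, Lemma~\ref{lem:DG} applies at both endpoints of $I$ and gives $\D(r/2,I_1)\le\eta\E(r)$. By \eqref{harm} with $k\in I$,
\[
 \D(\tau r,I_1)+\E(\tau r)\le C(\tau^2+\tau^{-n}\eta)\E(r)+C\tau^{-n}|I^*|^2\le\tfrac12\E(r)+\tfrac12C_1|I^*|^2,
\]
where we fix $\tau$, then $\eta$ and $C_1$. The right-hand side is again at most $\delta^{27/20}$. We can therefore repeat the argument with $I_1,I_2,\dots$.
\end{proof}

\begin{proposition}\label{prop:small}
There is $\delta_0=\delta_0(n,L)>0$ such that, if $u$ is normalized in $B_r(0)$ and $\D(r,[1-\delta_0,1])+\E(r)\le\delta_0^2$, then
\[
 \fint_{B_{sr}}|Du-Du(0)|\,dx\le C\varpi(s)\qquad(0<s\le1).
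\]
\end{proposition}

\begin{proof}
Call $(r,I)$ admissible if $I\subset[\frac9{10},\frac{11}{10}]$, $0<|I|\le\delta_0$, and $\D(r,I)+\E(r)\le2C_1|I|^2$. Consider such a pair, rescaled so that $r=1$, and put $\delta=|I|$.

\emph{Step 1. Comparison.} Let $\Theta_0,k$ realize $\E(1)$, and take $P_0,G$ from Lemma~\ref{lem:excess}. Let $z$ be the nearest-point projection of $w$ onto $I$. Then $\cL z=\diver^2F$ with $F=S_\delta(z)-S(k)-G$. By \eqref{null} and \eqref{moll}, $|F|\le C$ and $\int_{B_1}|F|\le C\delta^2$. Choose $R\in[R_0,2R_0]$ with $\int_{\partial Q_R}|F|\le C\delta^2$, and solve $\cL\tilde z=0$ in $Q_R$ with boundary values $z$. By Lemma~\ref{lem:comp}, $\tilde z$ takes values in $I$. So \eqref{stab1} gives
\[
 \|z-\tilde z\|_{L^2(Q_R)}\le C\big(\delta^{1-2\epsilon+19/10}\big)^{1/2}\le C\delta^{7/5}.
\]
Let $I'$ be given by Lemma~\ref{lem:osc} for $\tilde z$, and let $i$ be the least integer with $\tau^i\le\delta^{3\epsilon}R_0$. Then
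\begin{equation}\label{tail}
 \D(\tau^i,I')\le C\delta^{7/5-3n\epsilon},\qquad\text{where }\tfrac75-3n\epsilon>\tfrac{27}{20}.
\end{equation}

\emph{Step 2. A new admissible pair.} Let $i'$ be the least integer with $2^{-i'}\le\delta$, and set $r'=\tau^{i+i'}\in[\delta^C,\frac12]$. Lemma~\ref{lem:persist} for $(1,I)$ yields
\begin{equation}\label{between}
 \E(s)\le C\delta^2\qquad\text{for }r'\le s\le1.
\end{equation}
By \eqref{tail} and \eqref{between}, the same lemma applies to $(\tau^i,I')$ with the same $\delta$. Since $|(I')^*|\ge\delta^{5/4}$, it gives
\[
 \D(r',(I')^*)+\E(r')\le C\delta^3+C_1|(I')^*|^2\le2C_1|(I')^*|^2.
\]
Moreover $|(I')^*|\le h(\delta)$, where $h(\delta)=\delta-\delta^{11/10}$ in general and $h(\delta)=\delta^{1+\nu/2}$ under \eqref{QS}. We enlarge $(I')^*$ inside $I^*$ to length exactly $h(\delta)$.

\emph{Step 3. Iteration.} Starting from $(r_0,I_0)=(r,[1-\delta_0,1])$, we obtain pairs $(r_j,I_j)$ with $\delta_j=|I_j|$, $\delta_{j+1}=h(\delta_j)$ and $\delta_j^Cr_j\le r_{j+1}\le r_j/2$. They remain admissible, since the intervals move by at most $\sum_j\delta_j^{5/4}\le\sum_j(\delta_j-\delta_{j+1})\le\delta_0$.

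In general, $\delta_j\asymp(j+1)^{-10}$ and $\log(r/r_{j+1})\le C(j+1)\log(j+2)$. Hence \eqref{between} gives $\E(sr)^{1/2}\le C(1+\log\frac1s)^{-9}$. Under \eqref{QS}, $\log(1/\delta_j)$ grows geometrically, so $r_{j+1}\ge\delta_j^Cr$ and $\E(sr)^{1/2}\le Cs^\gamma$. In both cases we conclude by summing the mean oscillations of $Du$ over dyadic scales.
\end{proof}

\subsection{Decrease of the supremum}

\begin{proposition}\label{prop:alt}
For each $\theta\in(0,1)$ there are $\rho_1,\eta_1\in(0,\frac12)$, depending on $n,L,\theta$, such that every normalized solution in $B_1$ satisfies
\[
 \fint_{B_{\rho_1}}(1-w)\,dx\le\theta\qquad\text{or}\qquad\sup_{B_{\rho_1/2}}w\le1-\eta_1.
\]
\end{proposition}

\begin{proof}
Let $\delta\le\theta/2$ be small in terms of $n,L,\theta$, and set
\[
 k=1-\delta,\quad\kappa=\delta^{1/8},\quad\rho=\delta^{3\epsilon},\quad\rho_1=\rho R_0,\quad\delta'=\tfrac18\delta\rho^{n+1}.
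\]
Assume that the first alternative fails. Then
\begin{equation}\label{dens}
 |\{w\le k\}\cap B_{\rho_1}|\ge\tfrac12\theta|B_{\rho_1}|.
\end{equation}
Put $A=B_{1/2}\cap\{w>k\}$. Test \eqref{Tsub} with a cutoff $\chi$, and test $\diver J\ge0$ with $\chi^2(w-k)_+$. By \eqref{bochner},
\begin{equation}\label{cacc}
 \int_A|D\Theta|^2\,dx\le C\delta,\qquad\int_A|J|^2\,dx\le C\delta^2.
\end{equation}

\emph{Step 1. Localization in the values of $P$.} For a symmetric $n\times n$ matrix $\Xi$, define
\[
 \zeta=\Big(1+\exp\frac{|P-\Xi|-\kappa}{\kappa^3}\Big)^{-1},\qquad\Gamma=e^{2(w-k)/\kappa^6},\qquad V=\one_{\{w>k\}}\zeta\Gamma J.
\]
Where $w>\frac12$, we have $|D\zeta|\le2\kappa^{-3}\zeta|D\Theta|$. There \eqref{bochner} gives
\[
 \diver(\zeta\Gamma J)\ge\zeta\Gamma\big(\tfrac12|D\Theta|^2+2\kappa^{-6}|J|^2-2\kappa^{-3}|J||D\Theta|\big)\ge0.
\]
Since $J\cdot Dw\ge0$, it follows that $\diver V\ge0$.

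Let $E_\Xi=\{x\in B_{\rho_1}:w>1-\delta',\ |P-\Xi|<\kappa\}$. We estimate its measure, and may suppose that it is nonempty. Define $\cL$ by taking for $P_0$ a value of $P$ on $E_\Xi$. The function $z=k+\zeta(w-k)_+$ satisfies $\cL z=\diver V+\diver H+\diver^2F$, where
\[
 H=T_k^+D\zeta-\one_{\{w>k\}}(\Gamma-1)\zeta J,\qquad F=S_\delta(z)-S_\delta(k)-\zeta T_k^+.
\]
Both fields vanish where $w\le k$. On $A$ we have $0\le\Gamma-1\le C\kappa^2$ and
\[
 \big|S_\delta(z)-S_\delta(k)-\zeta\big(S_\delta(w)-S_\delta(k)\big)\big|\le C\delta\min\{\zeta,1-\zeta\}.
\]
Together with \eqref{Tlin} and \eqref{moll}, this gives $|F|+|H|\le Ch_\Xi$ on $A$, where
\[
 h_\Xi=\delta\zeta(|P-\Xi|+\kappa)+\delta\min\{\zeta,1-\zeta\}+\zeta\big(\delta\kappa^{-3}|D\Theta|+\kappa^2|J|\big).
\]
Let $d\Xi$ be Lebesgue measure on symmetric matrices, normalized so that balls of radius $\kappa$ have measure one. At each point of $A$,
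\[
 \int\zeta^2\,d\Xi\le C,\qquad\int\big(\zeta^2|P-\Xi|^2+\min\{\zeta,1-\zeta\}^2\big)\,d\Xi\le C\kappa^2.
\]
By \eqref{cacc} and $\delta=\kappa^8$, the quantity $e_\Xi=\delta^{-2\epsilon}\|h_\Xi\|_{L^2(A)}$ therefore satisfies
\begin{equation}\label{avg}
 \int e_\Xi^2\,d\Xi\le C\delta^{2-4\epsilon}\kappa^2.
\end{equation}

\emph{Step 2. Comparison.} We claim that
\begin{equation}\label{claim}
 |E_\Xi|\le C\theta^{-1}(e_\Xi/\delta')^2.
\end{equation}
Choose $R\in[R_0,2R_0]$ with $\|F\|_{L^2(\partial Q_R)}\le C\|h_\Xi\|_{L^2(A)}$. Solve $\cL\tilde z=\diver V$ in $Q_R$ with boundary values $z$. Then $\tilde z\le1$ by Lemma~\ref{lem:comp}, and $\|z-\tilde z\|_{L^2}\le Ce_\Xi$ by \eqref{stab2}.

If $|z-\tilde z|>\delta/2$ on a set of measure at least $\frac14\theta|B_{\rho_1}|$, then $|B_{\rho_1}|\le C\theta^{-1}(e_\Xi/\delta)^2$, and \eqref{claim} holds. Otherwise, \eqref{dens} shows that $\tilde z\le1-\delta/2$ on a subset of $B_{\rho_1}\subset Q_{\rho R}$ of measure at least $c\theta|Q_{\rho R}|$. Apply Lemma~\ref{lem:growth} to $2(1-\tilde z)/\delta$ with $\Lambda=C\delta^{-\epsilon}$. It gives $\tilde z\le1-4\delta'$ in $B_{\rho_1}$. On $E_\Xi$ we then have $w-\tilde z\ge3\delta'$, while $|w-z|\le\delta(1-\zeta)\le h_\Xi$. Chebyshev's inequality proves \eqref{claim}.

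\emph{Step 3. Conclusion.} Integrating \eqref{claim} in $\Xi$ and using \eqref{avg}, we find
\[
 \frac{|\{w>1-\delta'\}\cap B_{\rho_1}|}{|B_{\rho_1}|}\le\frac C\theta\,\delta^{-4\epsilon}\kappa^2\rho^{-3n-2}
 =\frac C\theta\,\delta^{\frac14-(9n+10)\epsilon}\le\frac C\theta\,\delta^{\frac1{10}}.
\]
Now $\delta'\ge\delta^2$ and $2n\epsilon<\frac1{10}$. For small $\delta$, Lemma~\ref{lem:DG}(a) thus applies in $B_{\rho_1}$ at the level $1-\delta'$ with $d=\delta'/2$. This gives the second alternative with $\eta_1=\delta'/2$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:local}}

\begin{proof}
\emph{Step 1. The estimate in the smooth setting.} Suppose that the first alternative of Proposition~\ref{prop:alt} holds. Then \eqref{harm} with $k=1$ gives
\[
 \D(s\rho_1,[1-\delta_0,1])+\E(s\rho_1)\le Cs^2+Cs^{-n}\theta\qquad(0<s\le\tfrac14).
\]
Fix $s$, and then $\theta$, so that the right-hand side is at most $\delta_0^2$. Proposition~\ref{prop:small} now shows that the first alternative implies $\fint_{B_t}|Du-Du(0)|\le C\varpi(t)$ for all $t\le1$.

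Let $u$ be a solution in $B_{2r}$, and let $M_0$ be the bound in Corollary~\ref{cor:sup}. Fix $x\in B_r$ and put $r_j=(\rho_1/2)^jr/2$. Suppose that $|Du|\le M_j$ in $B_{r_j}(x)$. If $M_j<2t_0$, we stop. Otherwise we normalize with $M_j$ and apply Proposition~\ref{prop:alt}, stopping if the first alternative holds. In the second alternative, \eqref{Hw} gives $|Du|\le M_{j+1}:=(1-c)M_j$ in $B_{r_{j+1}}(x)$, and we continue.

Let $j$ be the stopping index. The mean of $|Du-Du(x)|$ over $B_s(x)$ is at most $2M_i$ for $s\le r_i$ and $i\le j$. For $s\le r_j$, it is at most $4t_0$ or at most $CM_j\varpi(s/r_j)$. Since $(1-c)^i\le C\varpi(r_{i+1}/r)$ and $\varpi(s)\varpi(t)\le\varpi(st)$, we obtain
\[
 \fint_{B_s(x)}|Du-Du(x)|\le CM_0\varpi(s/r)+4t_0\qquad(0<s\le r/2).
\]
Comparing two centers gives
\begin{equation}\label{apriori}
 |Du(x)-Du(y)|\le CM_0\,\varpi\Big(\frac{|x-y|}{2r}\Big)+2^{n+3}t_0\qquad(x,y\in B_r).
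\end{equation}
The coefficient of the last term does not depend on $L$.

\emph{Step 2. Approximation.} Let $\varphi$ satisfy the assumptions of Theorem~\ref{thm:local}. Let $u$ be a local minimizer and $B=B_{2r}\Subset\Omega$. Choose probability densities $\chi_j\in C_c^\infty((0,1/j))$, and define
\[
 \ell_j(\tau)=\int\ell(\tau+s)\chi_j(s)\,ds\qquad(\tau\ge-j).
\]
Extend $\ell_j$ smoothly, with $\ell_j'>0$ and $\ell_j'=1$ near $-\infty$. Put $\varphi_j(t)=\int_0^te^{\ell_j(\log s)}\,ds$. For $j\ge-\log t_0$, conditions \eqref{H} and \eqref{QS} on $[\log t_0,\infty)$ pass from $\ell$ to $\ell_j$ with the same $L$. Also $\ell_j\to\ell$ uniformly on every such half-line. Consequently
\begin{equation}\label{approx}
 |\varphi_j-\varphi|\le\eta_j(1+\varphi)\quad\text{on }[0,\infty),\qquad\eta_j\to0.
\end{equation}

Let $u_j$ minimize the $\varphi_j$-energy in $u+W^{1,1}_0(B;\R^N)$. For fixed $j$, the function $\ell_j'$ lies between two positive constants, so $\varphi_j$ satisfies \eqref{uniform}. Thus $Du_j$ is locally H\"older continuous by \cite[Theorem~1.1]{Ok}; since $\ell_j''$ is bounded, \cite{DSV} also suffices. The integrand $\xi\mapsto\varphi_j(|\xi|)$ is smooth with positive definite Hessian. Difference quotients and Schauder theory then give $u_j\in C^\infty(B)$.

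By \eqref{approx} and minimality, the upper limits of $\int_B\varphi_j(|Du_j|)$ and $\int_B\varphi(|Du_j|)$ are at most $\int_B\varphi(|Du|)$. By \eqref{H}, $\varphi$ grows at least like $t^p$ for some $p>1$, and $\xi\mapsto\varphi(|\xi|)$ is strictly convex. Lower semicontinuity and uniqueness of the minimizer yield $u_j\rightharpoonup u$ in $W^{1,p}(B)$.

For each $t_0>0$, Corollary~\ref{cor:sup} and \eqref{apriori} apply to all but finitely many $u_j$. Hence the gradients $Du_j$ are bounded and equicontinuous on $\overline B_r$, and they converge uniformly there to $Du$. This proves Theorem~\ref{thm:local}. If $L$ does not depend on $t_0$, let $j\to\infty$ and then $t_0\to0$ in these estimates. This gives \eqref{est:log} and \eqref{est:holder}.
\end{proof}

\section{Failure of gradient continuity for smaller exponents}\label{sec:example}

As in \cite{MS,Mo}, we first choose a homogeneous map and then find the integrand. Our map vanishes on an open cone. We extend its stress into that cone by a device resembling Lawlor's vanishing calibrations \cite{La}. Constants in this section may depend on all the parameters.

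\begin{proof}[Proof of Theorem~\ref{thm:example}]
\emph{Step 1. Reduction to one variable.} Let $d=n-10\ge8$. For $(x,y)\in\R^d\times\R^{10}$, write $z=|y|/|x|$, $\hat x=x/|x|$ and $\hat y=y/|y|$. We look for a map
\[
 u(x,y)=\psi(z)\,x,\qquad\chi:=-\psi'\ge0.
\]
Then $Du=\hat x\otimes\big((\psi+z\chi)\hat x-\chi\hat y\big)+\psi(I_d-\hat x\otimes\hat x)$. With $v=|Du|$ and $W=z\psi+(1+z^2)\chi$, we have
\begin{equation}\label{ex:v}
 v^2=(\psi+z\chi)^2+\chi^2+(d-1)\psi^2,\qquad vv'=W\chi'-(d-1)\psi\chi.
\end{equation}
Put $h=9-(d-1)z^2$. Direct differentiation gives
\[
 \Delta u=-\big((1+z^2)\chi'+h\chi/z\big)\frac{\hat x}{|x|},\qquad Du\,Dz=-W\frac{\hat x}{|x|}.
\]
So $\sigma=a(z)Du/v$ is divergence free if $W(\log(a/v))'=-(1+z^2)\chi'-h\chi/z$. Because $(1+z^2)v^2-W^2=(d+(d-1)z^2)\psi^2$, this equation is equivalent to
\begin{equation}\label{ex:a}
 -Wv^2\frac{a'}a=\big(d+(d-1)z^2\big)\psi^2\chi'+(d-1)\psi\chi W+hv^2\frac\chi z .
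\end{equation}
We shall choose $\psi$ so that both $v$ and $a$ are strictly decreasing.

\emph{Step 2. The profile.} Set
\[
 q=d-3,\qquad z_0=2/\sqrt q,\qquad t=z^2/z_0^2,\qquad\beta=2/\vartheta-2\in(0,d-2).
\]
Then $(d-1)z_0^2\le\frac{28}5$, so $h>3$ on $[0,z_0]$. Choose a smooth function $e:(0,\infty)\to[0,\beta]$, equal to $\beta$ near $0$ and to $0$ on $[1,\infty)$, such that $\omega(s)=\exp\big(-\int_s^\infty e(r)\frac{dr}r\big)$ satisfies
\begin{equation}\label{ex:cut}
 \sup_{s>0}\,(1+e(s))(1+q\omega(s))<d-1.
\end{equation}
To achieve this, keep $e\le\frac1{2d}$ as $s$ decreases from $1$, until $\omega$ is so small that $(1+\beta)(1+q\omega)<d-1$. For small $\eta>0$, define
\[
 \chi(z)=qz(1-t)_+\,\omega(z/\eta),\qquad\psi(z)=\int_z^\infty\chi(s)\,ds.
\]
The map $u$ is Lipschitz and one-homogeneous. It vanishes for $z\ge z_0$ and equals $\psi(0)x\ne0$ for $y=0$, $x\ne0$. It is therefore not differentiable at the origin.

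For $0<z\le\eta$, with $e$ and $\omega$ evaluated at $z/\eta$, we have
\[
 \psi=1+O(\eta^2),\qquad W=z\big(1+q\omega+O(\eta^2)\big),\qquad z\chi'/\chi=1+e+O(\eta^2).
\]
Fix $\eta$ small. Then \eqref{ex:v}--\eqref{ex:cut} give
\begin{equation}\label{ex:top}
 -v'\asymp\chi\asymp z^{\beta+1},\qquad-a'/a\asymp\chi/z^2\asymp z^{\beta-1}\qquad(0<z\le\eta).
\end{equation}
For $\eta\le z\le z_0$, we have $\psi=(1-t)^2$, $W=z(1-t)(1+q+3t)$ and $v=(1-t)\sqrt K$, where $K=d+(2d-4)t+(d+8)t^2\ge d$. Substitution gives
\begin{align*}
 -v'&=qzK^{-1/2}\big(1+(q-4)t+(q+11)t^2\big),\\
 -\frac{a'}a&=q\,\frac{d(1-3t)(1-t)+(d-1)^2z^2(1-t)+hK}{z(1+q+3t)K}.
\end{align*}
Both expressions are smooth and positive on $[\eta,z_0]$, since $q\ge5$, $(1-3t)(1-t)\ge-\frac13$ and $hK>3d$.

Let $a$ solve \eqref{ex:a} with $a(z_0)=1$. It is bounded because $\beta>0$. Put $M=v(0)$, and define $\varphi$ on $[0,M]$ by $\varphi(0)=0$ and $\varphi'(v(z))=a(z)$. Then $\varphi'(0)=1$, and $\varphi''=a'/v'$ is smooth and positive on $[0,M)$. Near $M$, \eqref{ex:top} gives $\varphi''\asymp z^{-2}\asymp(M-v)^{-\vartheta}$. Extend $\varphi$ as a $C^1$ function with $\varphi''(s)=1+(s-M)^{-\vartheta}$ for $s>M$.

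\emph{Step 3. The stress where $u$ vanishes.} Let $r=|(x,y)|$, $\theta=\arctan z$ and $\theta_0=\arctan z_0$, and let $e_r,e_\theta$ be the corresponding unit vector fields. As $z\uparrow z_0$, we have $\psi/\chi\to0$, and hence $\sigma\to-\hat x\otimes e_\theta$. Put $m(\theta)=\cos^{d-1}\theta\,\sin^9\theta$ and $\theta_1=\theta_0+\frac\pi{2(n-1)}$. For $\theta_0\le\theta\le\theta_1$, define $\sigma=-\hat x\otimes X$, where
\[
 X=\frac{m(\theta_0)}{m(\theta)}\Big(\cos\big((n-1)(\theta-\theta_0)\big)e_\theta+\sin\big((n-1)(\theta-\theta_0)\big)e_r\Big).
\]
For $\theta>\theta_1$, set $\sigma=0$.

The function $m$ increases up to $\theta_*=\arctan(3/\sqrt{d-1})$, and
\[
 \theta_*-\theta_0\ge(\tan\theta_*-z_0)\cos^2\theta_*\ge\frac{(3-\sqrt{28/5})\sqrt{d-1}}{d+8}>\frac\pi{2(d+9)}.
\]
Thus $\theta_1<\theta_*$ and $|X|\le1$. Moreover $r\diver X=(n-1)X_r+(mX_\theta)'/m=0$, and $\hat x$ is constant along $e_r$ and $e_\theta$. The normal component of $\sigma$ is continuous across $\theta=\theta_0$ and $\theta=\theta_1$. The set $\{y=0\}$ has codimension $10$ and is removable for the bounded field $\sigma$. Hence $\diver\sigma=0$ in $\R^n$.

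Since $\varphi'(0)=1$, the subdifferential of $\xi\mapsto\varphi(|\xi|)$ at zero is the closed unit ball. So $\sigma$ is a subgradient at $Du$ almost everywhere. For every ball $B$ and every $\zeta\in W^{1,1}_0(B;\R^d)$,
\[
 \int_B\varphi(|Du+D\zeta|)\ge\int_B\varphi(|Du|)+\int_B\sigma:D\zeta=\int_B\varphi(|Du|).
\]
Replacing $u$ by $u/M$ and $\varphi(s)$ by $\varphi(Ms)$ gives the stated example.
\end{proof}

\end{document}
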